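# Slow annealing in Ising $p$-spin glasses: a proof of state following

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study heat-bath annealing of the fully connected Ising $p$-spin glass, for any $p\ge3$. Starting from a planted equilibrium configuration below the dynamical temperature, we prove that the energy and the overlap are exactly those of the following state computation, as long as the followed state is stable. This holds for all annealing times from a large constant to an exponential of the size. We also bound the energy reached from infinite temperature. For $p=3$ it lies below $-0.7596$, strictly under the threshold states at $-0.7577$.

Can a static computation tell where a slow annealing ends? In a ferromagnet one selects a phase and follows it. A mean-field glass has exponentially many phases, and two static recipes have competed. One looks for the most numerous states, called threshold states. The other follows the state that the system already occupies.

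Krzakala and Zdeborová [1] compared both recipes with simulations of the Ising 3-spin glass. Their annealings agreed with the followed states and crossed the threshold energy. The evidence was numerical, and the prediction itself was a non-rigorous cavity computation.

We prove two theorems about this experiment. Theorem 1 shows that state following is exact for every $p\ge3$, throughout the stable range of the followed state. Theorem 2 shows that annealing the 3-spin glass from infinite temperature ends below the threshold. Both rest on a description of the measures that the dynamics leaves almost invariant, so we never need to solve the dynamical equations.

## 1. The following state computation

The model is
$$H(x)=\langle J,\Phi(x)\rangle=\sqrt{p!/N^{p-1}}\sum_{i_1<\dots<i_p}J_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},$$
with standard Gaussian couplings and weight $e^{\beta H(\sigma)}$ on $\{\pm1\}^N$. In the units of [1], the temperature is $T=1/(\sqrt2\beta)$ and the energy is $-H/(\sqrt2N)$.

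We write $x\cdot y=N^{-1}\sum_ix_iy_i$, $\|x\|^2=x\cdot x$, and $h_i=\partial_iH(\sigma)$ for the local fields. The letters $z,Z$ denote standard Gaussians. Set
$$\xi(q)=q^p,\qquad v(q)=\xi'(1)-\xi'(q),\qquad \Omega(q)=\tfrac{\beta^2}2\,[1-\xi(q)-(1-q)\xi'(q)].$$

As in [1], the initial configuration is planted: $\sigma^*$ is uniform and $J=W+\beta_1\Phi(\sigma^*)$, with $W$ standard Gaussian. Given $J$, the configuration $\sigma^*$ is a Gibbs sample at $\beta_1$. Above the static transition temperature, $J$ is within $o(1)$ of a standard Gaussian in total variation [2]. There our results also hold for an equilibrium start in the unplanted model.

The following state equations [3, 4] for the overlap $r$ with $\sigma^*$ and the self-overlap $q$ are
$$r=\mathbb E\tanh u,\quad q=\mathbb E\tanh^2u,\qquad u=A+Bz,\quad A=\beta\beta_1\xi'(r),\quad B^2=\beta^2\xi'(q).\tag1$$
They predict $H/N=e(\beta)$ and a free entropy $f(\beta)$, where
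$$e=\beta[1-\xi(q)]+\beta_1\xi(r),\qquad f=\mathbb E\log2\cosh u+\Omega(q)+\beta\beta_1[\xi(r)-r\xi'(r)].\tag2$$
Since $f$ is stationary in $(r,q)$, we have $f'=e$ along a branch of solutions.

Let $D=\operatorname{sech}^2u$ and $Q(\Delta)=\mathbb E\tanh^2(u+\Delta\sigma+\sqrt\Delta Z)$, where $\sigma=\pm1$ has conditional mean $\tanh u$. We call a solution with $q>0$ **stable** if three conditions hold.

- **(S1)** The replicon is positive: $\beta^2\xi''(q)\,\mathbb ED^2<1$.
- **(S2)** There is no spinodal: $1$ is not an eigenvalue of the Jacobian of the map (1).
- **(S3)** The state does not shatter: $\beta^2[\xi'(Q(\Delta))-\xi'(q)]<\Delta$ for all $\Delta>0$.

At $\beta=\beta_1$ and $r=q$, the equations reduce to $\lambda=\beta_1^2\xi'(F(\lambda))$, where $F(\lambda)=\mathbb E\tanh^2(\lambda+\sqrt\lambda z)$ and $q=F(\lambda)$. Nonzero solutions appear at the dynamical transition,
$$\beta_d^2=\min_{\lambda>0}\lambda/\xi'(F(\lambda)).$$
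For $\beta_1>\beta_d$, the *followed state* is the branch of (1) through the largest solution $\lambda_1$.

**Lemma 1.** (i) Suppose $0\le A\le B^2$, $B^2>2(p-2)/(p-1)$ and $\beta^2\xi''(q)\mathbb ED^2\le1$. Then $\xi'\circ Q$ is strictly concave, and (S3) holds.

(ii) For $\beta_1>\beta_d$, the followed state is stable in an open interval around $\beta_1$. At $\beta_1$ its Jacobian has real eigenvalues smaller than $1$, and $\lambda-\beta_1^2\xi'(F(\lambda))$ is increasing on $[\lambda_1,\infty)$.

*Proof.* (i) Itô's formula and a change of measure give
$$Q'(\Delta)=e^{-\Delta/2}\,\mathbb E[\operatorname{sech}u\,\operatorname{sech}^3(u+\sqrt\Delta Z)].$$
The symmetrized density of $u$, multiplied by $\operatorname{sech}u$, is proportional to $e^{-u^2/2B^2}\cosh(Au/B^2)/\cosh u$. This function is even and unimodal, and so is its convolution with $\operatorname{sech}^3$. The expectation therefore decreases in $\Delta$, so $Q''\le-Q'/2$. Also $Q'/Q\le Q'(0)/q\le1/[(p-1)B^2]$. Hence $(p-2)Q'^2+QQ''<0$, which is the claimed concavity.

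(ii) We have $1-F=e^{-\lambda/2}\mathbb E\operatorname{sech}(\sqrt\lambda z)$ and $F'=e^{-\lambda/2}\mathbb E\operatorname{sech}^3(\sqrt\lambda z)$. Since $\operatorname{sech}x\ge e^{-x^2/2}$, we get $(p-1)\lambda F'>F$ whenever
$$p-1>\sqrt{1+3\lambda}\;\frac{e^{\lambda/2}-1}\lambda+\frac{\sqrt{1+3\lambda}}{2+\lambda}.$$
The second term is below $0.7$. The first is increasing, below $1.3$ at $\lambda=1$ and below $2.3$ at $\lambda=2$. So the minimizer $\lambda_d$ exceeds $1$ for $p=3$, and exceeds $2$ for $p\ge4$.

Part (i), applied at $\beta_d$ with $Q(\Delta)=F(\lambda_d+\Delta)$, shows that $\xi'\circ F$ is strictly concave beyond $\lambda_d$. As $\lambda_1>\lambda_d$, this gives the monotonicity, (S1) and (S3). The Jacobian has right eigenvector $(1,1)$ with eigenvalue $\beta_1^2\xi''\mathbb ED^2$. It has left eigenvector $(1,-1)$ with the smaller eigenvalue $\beta_1^2\xi''\mathbb E[D(1-2\tanh^2u)]$. Stability persists near $\beta_1$ by continuity. ∎

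## 2. The dynamics, and a few tools

Each spin is redrawn at rate one, with mean $\mu_i=\tanh(\beta h_i+y_i)$. The external field $y$ is zero except in one auxiliary step. The symbols $o(1)$ and $\approx$ refer to convergence in probability, and "w.h.p." means with probability tending to one.

We use the standard bound on Gaussian tensors. The $p$-linear form of $H$ is at most $KN\prod_j\|x^j\|$, where $K$ has bounded moments and is at most a constant with probability $1-e^{-cN}$. Thus $\nabla H$ and $\nabla^2H$ are bounded and Lipschitz on the unit ball.

**Work.** Let $\mathcal W(t)=N^{-1}\int_0^tH(\sigma(s))\,d\beta(s)$ and $Z_\beta(\mathcal A)=\sum_{\sigma\in\mathcal A}e^{\beta H(\sigma)}$. If the initial measure is at most $e^{\beta(0)H-Nf_0}$, then
$$\mathbb E\big[e^{N\mathcal W(t)};\ \sigma(t)\in\mathcal A\big]\le e^{-Nf_0}Z_{\beta(t)}(\mathcal A).\tag3$$
This is Jarzynski's identity [5]. It holds because $e^{\beta(t)H}$ solves the forward equation weighted by $e^{N\mathcal W}$.

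**Metastability.** For a random measure $\nu$, let $\iota(\nu)$ be the relative entropy of $\nu(\sigma_i\,|\,\sigma_{-i})$ with respect to the heat-bath rule, averaged over $i$, over $\sigma\sim\nu$ and over the disorder. Call $\nu$ *metastable* if $\iota(\nu)\to0$. This is the local stationarity of [6].

If $\nu_t$ is the law of $\sigma(t)$ given the disorder, and $S$ denotes entropy, then
$$\frac d{dt}\,\frac1N\mathbb E[S(\nu_t)+\beta H]\ge\dot\beta\,\frac{\mathbb EH}N+\iota(\nu_t).$$
Hence $\int\iota(\nu_t)\,dt\le C$ for any bounded monotone schedule. A long annealing is therefore metastable at all but a vanishing fraction of times.

**Concentration.** Let $P_t=e^{t\mathcal L}$ be the heat-bath semigroup at fixed $\beta$. By the *$\nu$-dynamics* we mean the stationary reversible process that redraws each spin from its conditional law under $\nu$.

**Lemma 2.** Let $\phi=N^{-1}\sum_i\phi_i(\sigma_i,h_i)$, where the $\phi_i$ and their first two derivatives are bounded. For fixed $t$,
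$$\phi(\sigma(t))\approx P_t\phi(\sigma(0)),$$
both for the heat-bath dynamics and for the $\nu$-dynamics of a metastable $\nu$. The $\phi_i$ may depend on the disorder, on $\sigma(0)$ and on independent randomness.

*Proof.* Subscripts on $V=P_t\phi$ denote discrete derivatives. Let $\omega_i=(1-\sigma_i\mu_i)/2$ be the flip rate and $G_{ij}=\partial_j\mu_i$. The discrete product rule gives
$$\partial_tV_j=\mathcal LV_j-V_j+\sum_iG_{ij}(V_i-2\sigma_jV_{ij}).$$
Consequently
$$(\partial_t-\mathcal L)\sum_jV_j^2\le\sum_{ij}\big(2G_{ij}V_iV_j-4\sigma_jG_{ij}V_jV_{ij}-4\omega_iV_{ij}^2\big)\le\sum_{ij}\Big(2G_{ij}V_iV_j+\frac{G_{ij}^2}{\omega_i}V_j^2\Big).$$
With $H_{ij}=\partial_i\partial_jH$, we have $|G_{ij}|\le C\omega_i|H_{ij}|$ and $G_{ij}=\beta(1-\mu_i^2)H_{ij}+O(H_{ij}^2)$. The Hessian has bounded operator norm, so $(H_{ij}^2)$ has bounded row and column sums. The right side is thus at most $C\sum_jV_j^2$.

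The same estimates give $\sum_jV_j^2\le C/N$ at $t=0$. By the maximum principle, $\sum_jV_j^2\le Ce^{Ct}/N$.

Now consider $s\mapsto P_{t-s}\phi(\sigma(s))$. Its martingale part has variance $O(1/N)$. Its drift vanishes for the heat-bath dynamics. For the $\nu$-dynamics the drift is $O(\sqrt\iota)$ in mean, by the Cauchy–Schwarz and Pinsker inequalities. ∎

## 3. Where the question stood

Threshold states govern the pure spherical model, as predicted by Cugliandolo and Kurchan [7] and proved in the low-temperature limit by Sellke [8]. For Ising spins, Montanari and Ricci-Tersenghi showed that the one-step threshold states are unstable [9] and proposed isocomplexity [10]. Rizzo computed the marginal states [11].

State following goes back to Franz and Parisi [3] and was developed for discrete spins in [4]. In spherical models it can be compared with closed dynamical equations [3, 12], which Dembo and Subag derived rigorously for Gibbs initial conditions [13]. Mixed spherical models can lose the followed solution and relax below the threshold [14, 15].

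Rigorous sampling guarantees for annealing are available at high temperature, for spherical models [16] and for the Sherrington–Kirkpatrick model [17]. We know of no published proof of either observation of [1] in the glassy phase of the Ising $p$-spin model.

Our static estimates borrow Bolthausen's iteration and conditional first moment [18], conditioning on subspaces as in Belius [19], and Celentano's conditional Sudakov–Fernique argument [20]. The link between small entropy production and the fluctuation–dissipation relation is from [21]. Stein's identity was applied to equilibrium local fields in [22].

## 4. Metastable measures are made of TAP states

Define the Thouless–Anderson–Palmer (TAP) cavity field
$$g(m)=\nabla H(m)-\beta\,\xi''(\|m\|^2)(1-\|m\|^2)\,m.$$

**Proposition.** Let $J$ be standard or planted, and let $\beta$ be bounded. Let $\nu$ be metastable and $\sigma\sim\nu$. The measure $\nu$, the field $y$ and a label vector $w$ may depend on $J$ and on further disorder. Assume that $\|w\|$ and $\|y\|$ are bounded in probability, and that $y$ is independent of $J$ given $\sigma$.

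Then there is a random $m\in[-1,1]^N$ such that every limit of the empirical law of $(w_i,y_i,m_i,g_i(m),\sigma_i,h_i)$ almost surely has the following form. Conditionally on $(w,y,m,g)$,
$$\mathbb E\sigma=m=\tanh(\beta g+y),\qquad h=g+\beta v\sigma+\sqrt v\,Z,\tag4$$
where $Z$ is independent of the rest, $v=v(q)$, and $q$ is the mean of $m^2$.

*Proof.* All trajectories in this proof follow the $\nu$-dynamics. We pass to subsequences as needed.

**Finding $m$.** Let $m_t(\sigma)$ be the heat-bath mean at time $t$ from $\sigma$, and let $c_t(\sigma)=\sigma\cdot m_t(\sigma)$. Lemma 2, used forward and backward in time, gives
$$c_t(\sigma(0))\approx\sigma(0)\cdot\sigma(t)\approx c_t(\sigma(t)).$$
By the spectral theorem, the mean square increment of any observable over time $s$ is at most $1+s/t$ times its value over time $t$. So $c_t$ is conserved over all fixed times.

Run independent trajectories from one point. By reversibility, any two of them join into a stationary trajectory, so $m_s\cdot m_t\approx c_{s+t}$. In the limit $c$ is bounded, Lipschitz and midpoint convex. It therefore decreases to some $q$.

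Attaching trajectories at both $\sigma(0)$ and $\sigma(t)$ gives
$$\|m_n(\sigma(0))-m_n(\sigma(t))\|^2\approx2c_{2n}-2c_{2n+t}.$$
Take $m=m_n$, with $n\to\infty$ slowly. Then $m$ is conserved over fixed times, $\|m\|^2\approx q$, and $\|m_t-m\|^2\approx c_{2t}-q$.

Fix a Lipschitz function $\psi$ with $|\psi|\le1$. The weights $\psi_i=\psi(w_i,y_i,m_i,g_i)$ are also conserved. Since $\psi\cdot\sigma(t)\approx\psi\cdot m_t$, stationarity and $t\to\infty$ give $\psi\cdot\sigma\approx\psi\cdot m$. Thus $\sigma$ has conditional mean $m$.

**Responses.** For a vector $X$ with bounded entries, let $\Sigma_X(s)$ be the sum of $N^{-1}X_i(\sigma_i^{\rm new}-\mu_i)$ over the updates before time $s$. We claim
$$\Sigma_X(s)\approx\begin{cases}0&\text{if $X$ is determined at the start of the trajectory,}\\X\cdot(\sigma(s)-\sigma(0))&\text{if $X$ is determined at its end.}\end{cases}\tag5$$
In both cases $X$ may also use independent randomness. In the first case the sum is a martingale of variance $O(1/N)$ plus a drift $O(\sqrt\iota)$. In the second, write $\sigma^{\rm new}-\mu=(\sigma^{\rm new}-\sigma^{\rm old})+(\sigma^{\rm old}-\mu)$ and reverse time.

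Likewise, for a bounded smooth $\chi$, the sum of $N^{-1}\psi_i\chi(h_i)(\sigma_i^{\rm old}-\mu_i)$ over a time interval vanishes by reversal. Read forward, its compensator is $\int\psi\chi(h)\cdot(\sigma-\mu)\,dt$. Shrinking the interval gives, in the limit law,
$$\mathbb E[\sigma\,|\,w,y,m,g,h]=\tanh(\beta h+y).\tag6$$

**Shifting the couplings.** From $\sigma^0\sim\nu$, run $k$ independent branches of length $L$, with end points $\sigma^1,\dots,\sigma^k$. Draw independent signs $\epsilon_i$ with means $\psi_i(\sigma^0)$. Observe $\tilde h^a=h(\sigma^a)+Z^a$ with fresh Gaussian noise, and set
$$X_i^a=\epsilon_i\,\chi(\sigma_i^a,\tilde h_i^a),$$
where $\chi$ and its derivatives are bounded. In the empirical averages below, $\epsilon$ can be replaced by $\psi(\sigma^a)$, by the law of large numbers and conservation of $\psi$.

Let $\mathbb Q$ be the joint law of $J$, of $(y,\sigma^0,\epsilon)$, of the branches with their update times, and of the observations. Let $\mathbb Q_0$ be the law in which $J$ is a standard Gaussian independent of $(y,\sigma^0,\epsilon)$, and the branches follow the heat-bath rule. The chain rule gives
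$$\mathrm{KL}(\mathbb Q\|\mathbb Q_0)\le N(\beta_1^2/2+2\log2+kL\iota),\tag7$$
with $\beta_1=0$ in the unplanted case. As $N\to\infty$, the bound per spin is independent of $k$ and $L$.

Let hats denote averages over branches, and let $d\Phi$ be the differential of $\Phi$. Define
$$j=\frac1k\sum_ad\Phi(\sigma^a)X^a-d\Phi(\hat\sigma)\hat X.$$
Let $\Lambda_\lambda$ be the ratio of the $\mathbb Q_0$-densities at $J+\lambda j$ and at $J$, with all other variables held fixed. Since $j$ is a function of those other variables, $\mathbb E_{\mathbb Q_0}\Lambda_\lambda=1$. The entropy inequality and (7) give
$$\mathbb E_{\mathbb Q}\max_\pm\log\Lambda_{\pm\lambda}\le CN.\tag8$$

We now compute $\Lambda_\lambda$. The shift adds $\lambda U(\sigma)$ to the local fields. Up to $O(1/N)$ per entry,
$$U=\frac1k\sum_a\mathcal K(\sigma^a,X^a)-\mathcal K(\hat\sigma,\hat X),\qquad\mathcal K(x,X)=\xi'(x\cdot\sigma)X+\xi''(x\cdot\sigma)(X\cdot\sigma)\,x.$$

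Let $\sigma$ be the configuration at time $s$ on branch $b$. Its overlap with $\sigma^b$ is $C_s\approx c_{L-s}$. Its overlap with every other end point is $\bar c_s\approx c_{L+s}$. Put $\Gamma_s=X^b\cdot\sigma$.

For $a\ne b$, Lemma 2 shows that $X^a\cdot\sigma\approx\gamma_s$, a value independent of $a$. Applied to the trajectory from $\sigma^a$ to $\sigma$, it also gives $\gamma_s\approx X^a\cdot m_{L+s}(\sigma^a)$. The numbers $X^a\cdot m$ agree up to $o(1)$ as well, so $\gamma_s=X^b\cdot m+O(\sqrt{c_L-q})+o(1)$.

The leading terms of $U$ therefore cancel:
$$kU\approx[\xi'(C_s)-\xi'(\bar c_s)]X^b+[\xi''(C_s)\Gamma_s-\xi''(\bar c_s)\gamma_s]\sigma^b+O(1)\hat X+O(1)\hat\sigma.\tag9$$
The $O(1)$ coefficients are scalars. Similarly $U(\hat\sigma)=O(1/k)$, and so
$$\frac{|j|^2}N\approx\frac1k\sum_aX^a\cdot U(\sigma^a)-\hat X\cdot U(\hat\sigma)=O(1/k).$$
All second-order terms of $N^{-1}\log\Lambda_\lambda$ are thus bounded by $C_L\lambda^2/k$. There are three first-order terms, whose coefficients we list.

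1. The Gaussian density of $J$ gives $\nabla H(\hat\sigma)\cdot\hat X-k^{-1}\sum_bh(\sigma^b)\cdot X^b$. Here $\|\hat\sigma-m_L\|=O(k^{-1/2})$.

2. The observations give the branch average of $[\xi'(1)-\xi'(c_{2L})]\,Z^b\cdot X^b$, up to $O(1/k)$.

3. The updates give $\beta N^{-1}\sum U_i(\sigma_i^{\rm new}-\mu_i)$. The scalars in (9) are asymptotically Lipschitz in $s$, so we can approximate them by step functions and use (5). Up to $O(1/k)$, the vectors $\hat X$ and $\hat\sigma$ do not depend on branch $b$, and they contribute nothing. What remains is the branch average of
$$\beta\int_0^L\Big(d[\xi'(C_s)\Gamma_s]-\xi'(\bar c_s)\,d\Gamma_s-\xi''(\bar c_s)\gamma_s\,dC_s\Big).$$
Both $C_s$ and $\bar c_s$ are monotone, and $q\le\bar c_s\le c_L$. Integrating the second term by parts, we obtain $\beta[v\sigma^b-\xi''(q)(1-q)m]\cdot X^b+O(\sqrt{c_L-q})$.

The three coefficients add up to minus the branch average of
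$$E^b=\big(h(\sigma^b)-g-\beta v\sigma^b-vZ^b\big)\cdot X^b.$$
The $E^b$ agree up to $o(1)$, by Lemma 2 after truncating $h$ and $g$. So (8) gives
$$\limsup_N\mathbb E|E^1|\le\frac C\lambda+C_L\Big(\frac\lambda k+\frac1{\sqrt k}\Big)+C\,\mathbb E\sqrt{c_L-q}.$$
By stationarity, the left side does not depend on $k$ or $L$. Sending $k$, then $\lambda$, then $L$ to infinity shows that it is zero.

**Identifying the law.** Take for $\chi$ the real and imaginary parts of $\mathbf 1_{\sigma=\pm1}e^{it\tilde h}$, and integrate over the noise. Conditionally on $(w,y,m,g,\sigma)$, we find
$$\mathbb E[(h-g-\beta v\sigma)e^{ith}]=itv\,\mathbb Ee^{ith}.$$
This characterizes the Gaussian law in (4). If $v>0$, Bayes' rule gives $\sigma$ the weight $(1+\sigma m)e^{\beta\sigma(h-g)}$ given $h$. Comparing with (6) yields $m=\tanh(\beta g+y)$. If $v=0$, then $h=g$ and (6) yields this directly. ∎

## 5. Annealings stay in the followed state

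**Theorem 1.** Let $p\ge3$ and $\beta_1>\beta_d$. Suppose that the followed state is stable on the closed interval between $\beta_1$ and $\beta_2>0$. Start from $\sigma^*$, wait a time $\tau$ at $\beta_1$, and then move $\beta$ linearly to $\beta_2$ in a time $\tau$.

There is $c>0$ such that, whenever $\tau\to\infty$ with $\tau\le e^{cN}$, the configuration at each inverse temperature $\beta$ of the ramp satisfies
$$H(\sigma)/N\to e(\beta),\qquad\sigma\cdot\sigma^*\to r(\beta)\qquad\text{in probability.}$$

The time $\tau$ may grow arbitrarily slowly. The theorem thus includes the limit of large size followed by vanishing cooling rate. The waiting period does not affect the law of the energy, since the start is at equilibrium.

We use the gauge $\sigma^*=(1,\dots,1)$. Let $\pi_\beta$ be the law of $(u,\sigma,h)$, where $u=A+Bz$, the spin $\sigma$ has mean $\tanh u$, and $h=u/\beta+\beta v(q)\sigma+\sqrt{v(q)}Z$. Under this law $\mathbb E[\sigma h]=p\,e(\beta)$. Recall also that $\sigma\cdot h=pH/N$. Distances between laws are bounded-Lipschitz distances.

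### The landscape around the state

**Lemma 3.** There are constants $c,C,\eta>0$, vectors $m_\beta=\tanh u_\beta$ and a subspace $\mathcal V\ni\sigma^*$, with orthogonal projection $P$, for which the following hold w.h.p. throughout the interval. Write $R=\|P(\sigma-m_\beta)\|$.

(a) We have $m_\beta\cdot\sigma^*\approx r$, $\|m_\beta\|^2\approx q$ and $\beta g(m_\beta)\approx u_\beta$. The map $\beta\mapsto m_\beta$ has jumps $o(1)$.

(b) If $n\in[-1,1]^N$ and $\|n-m_\beta\|\le\eta$, then $\|n-m_\beta\|\le C\|n-\tanh\beta g(n)\|+o(1)$.

(c) For $0\le\rho\le\eta$, we have $N^{-1}\log Z_\beta(\rho\le R\le\eta)\le f(\beta)-c\rho^2+o(1)$.

(d) Fix $\eta'>0$. The configurations with $R\le\eta$ whose empirical law of $(u_\beta,\sigma,h)$ is at distance at least $\eta'$ from $\pi_\beta$ have $N^{-1}\log Z_\beta\le f(\beta)-c(\eta')$, with $c(\eta')>0$.

*Proof.* We may add Gaussian couplings with repeated indices, which makes $W$ rotation invariant. By a net argument, this changes $H/N$ and $\nabla H$ by $o(1)$, uniformly on the cube.

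**Construction.** On a finite grid of temperatures, run $k$ steps of Bolthausen's iteration. Start from $m^0=0$ and $u^1=A\sigma^*+Bz^0$, with $z^0$ an independent Gaussian vector, and set
$$m^j=\tanh u^j,\qquad u^{j+1}=\beta\nabla H(m^j)-\beta^2(1-q)\,\xi''(m^j\cdot m^{j-1})\,m^{j-1}.\tag{10}$$
Let $u_\beta$ be $u^k$ at the nearest grid point. Let $\mathcal V$ be spanned by $\sigma^*$ and all the $m^j$, omitting those that are asymptotically combinations of earlier ones.

Errors $o(1)$ now refer to $N\to\infty$, followed by $k\to\infty$ and refinement of the grid. All constants are independent of $k$ and of the grid. In the end we may therefore let both vary slowly with $N$.

Let $H_W$ be the unplanted part of $H$. State evolution for tensors [23, Proposition 3.1] says that for $x\in\mathcal V$,
$$\nabla H_W(x)=\zeta(x)+(\text{an Onsager term in }\mathcal V).$$
The coordinates of the vectors $\zeta(x)$ converge empirically, with second moments, to centred Gaussians of covariance $\xi'(x\cdot x')$. Euler's identity and Gaussian integration by parts give $H_W(x)/N\approx x\cdot\zeta(x)$. These relations are polynomial in $x$. Finitely many evaluations determine them, and they can be differentiated.

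In particular, $u^{j+1}\approx A+\beta\zeta(m^j)$ has the law of $A+Bz$. The overlap of successive iterates evolves by an increasing convex map of $[0,q]$. This map fixes $q$, with slope less than one by (S1). Hence $u^{k+1}\approx u^k$, which proves the first sentence of (a).

We condition on $z^0$ and on $\nabla H(x)$ for all $x\in\mathcal V$. Each iterate is determined by the gradients on the span of its predecessors. So the components of $W$ with at least two indices in $\mathcal V^\perp$ remain fresh Gaussians.

**Two functionals.** Let $S(n)$ be the entropy per spin of the product measure with mean $n$, and let $x=Pn$. Define
$$\mathcal F(n)=S(n)+\beta H(n)/N+\Omega(\|n\|^2),$$
$$\Psi(n)=S(n)+\beta\big[H(x)/N+\nabla H(x)\cdot(n-x)\big]+\Omega(\|x\|^2).$$
At $m=m_\beta$, both equal $f+o(1)$ and have gradient $o(1)$. We bound their second variations in a direction $\delta=\delta_\parallel+\delta_\perp$, where $\delta_\parallel=P\delta$.

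Write $u_\beta=A+Bz$ and $\kappa_j=\beta^2\xi^{(j)}(q)$. Let $\ell_1,\ell_m,\ell_z$ be the overlaps of $\delta$ with $\sigma^*,m,z$. Let $\zeta',\zeta''$ be the derivatives of $\zeta$ at $m$ along $\delta_\parallel$.

The part of $\beta\,\delta\cdot\nabla^2H_W\delta$ that involves $\delta_\parallel$ is $2\beta\,\delta\cdot\zeta'+\beta\,m\cdot\zeta''$. Integration by parts gives $\beta\,m\cdot\zeta''\approx(1-q)\kappa_3\ell_m^2$.

The remaining part occurs only in $\mathcal F$. It is a fresh Gaussian orthogonal quadratic form in $\delta_\perp$. When bounding a supremum over $\delta$, the Sudakov–Fernique inequality and Gaussian concentration allow us to replace it by $2\sqrt{\kappa_2}\,\|\delta_\perp\|\,\delta_\perp\cdot Z$, with $Z$ a fresh Gaussian vector.

In both cases we obtain a term $2\delta\cdot Y$, where $Y$ is empirically Gaussian. Its variance is $\kappa_2\alpha^2+\kappa_3\ell_m^2$, with $\alpha=\|\delta\|$ for $\mathcal F$ and $\alpha=\|\delta_\parallel\|$ for $\Psi$. Its covariance with $z$ is $\kappa_2\ell_m/B$. Thus
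$$Y=\frac{\kappa_2\ell_m}Bz+sz',\qquad s^2=\kappa_2\alpha^2+\Big(\kappa_3-\frac{\kappa_2^2}{B^2}\Big)\ell_m^2.$$
Here $z'$ is empirically standard and independent of $z$. This holds uniformly in $\delta$, because $Y$ ranges over a finite-dimensional space.

The term $\Omega$ contributes $-(1-q)\kappa_2\alpha^2+2[\kappa_2-(1-q)\kappa_3]\ell_m^2$. In mean-value form, the entropy contributes $-\delta\cdot(\delta/\tilde D)$, where $0<\tilde D_i\le1$ and $|\tilde D_i-D_i|\le2|\delta_i|$.

When we add these terms and the planted one, $\kappa_3$ cancels. With $\ell'=\delta\cdot z'$, the second variation is bounded up to $o(1)$ by
$$\mathcal Q=\mathcal Q_0+2s\ell'-(1-q)s^2-\delta\cdot(\delta/\tilde D),$$
$$\mathcal Q_0=\beta\beta_1\xi''(r)\ell_1^2+\frac{2\kappa_2}B\ell_m\ell_z+\Big(2\kappa_2-\frac{(1-q)\kappa_2^2}{B^2}\Big)\ell_m^2.$$

**Longitudinal directions.** We claim that $\mathcal Q_0<\mathbb E[\delta^2/D]$ for nonzero functions $\delta(z)$. First multiply $\xi''$ by a factor $\theta$ running from $0$ to $1$, at $\beta=\beta_1$. Then vary $\beta$, with $\theta=1$.

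The claim holds at $\theta=0$. Since $\mathcal Q_0$ has finite rank, the claim can only fail after a zero mode appears. Absorbing $\theta$ into $\xi''$ and $\kappa_2$, such a mode has the form
$$\delta=D\Big[\beta\beta_1\xi''(r)\ell_1+\frac{\kappa_2\ell_m}Bz+t\,m\Big],\qquad t=\frac{\kappa_2}B(\ell_z+2B\ell_m)-\frac{(1-q)\kappa_2^2}{B^2}\ell_m.$$
Integration by parts gives $\ell_z+2B\ell_m=(1-q)\kappa_2\ell_m/B+tB\,\mathbb ED^2$. Hence $t=t\kappa_2\mathbb ED^2$, and $t=0$ by (S1).

The mode then says that $(\ell_1,2\ell_m)$ is an eigenvector of the Jacobian of (1), with eigenvalue $1/\theta$. Lemma 1(ii) excludes this on the first part of the path, and (S2) excludes it on the second.

**All directions.** For small $\varepsilon>0$, define $1/D_\varepsilon=1/D-\varepsilon\kappa_2$. By (S1), $\mathbb ED_\varepsilon<1-q+\varepsilon$. Moreover,
$$2s\ell'-(1-q)s^2\le\frac{\ell'^2}{1-q+\varepsilon}+\varepsilon\kappa_2\|\delta\|^2+C\varepsilon\ell_m^2.$$
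In the limiting Gaussian space, split $\delta$ into $\mathbb E[\delta|z]$ and a remainder. Use the longitudinal claim for the first part and Cauchy–Schwarz for the second. This gives
$$\mathcal Q_0+C\varepsilon\ell_m^2+\frac{\ell'^2}{1-q+\varepsilon}\le(1-c)\,\mathbb E[\delta^2/D_\varepsilon].$$
This inequality depends only on the Gram matrix of $(1,m,z,z')$ with weight $D_\varepsilon$. With a smaller $c$, it therefore survives the passage to empirical averages and from $D$ to $\tilde D$. So $\mathcal Q\le-c\|\delta\|^2$ in a ball of fixed radius. In a smaller ball, this absorbs the Taylor remainders $O(\|\delta\|^3)$.

**Proof of (b).** We may assume that the residual $\|n-\tanh\beta g(n)\|$ is small. Put $n'=\tanh\beta g(n)$. Then $\nabla\mathcal F(n')=\beta g(n')-\beta g(n)$ has norm $O(\|n-n'\|)$. For $\delta=n'-m$, we have shown
$$\delta\cdot[\nabla\mathcal F(n')-\nabla\mathcal F(m)]\le-c\|\delta\|^2+o(1),$$
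and (b) follows.

At fixed $k$, the output of (10) is continuous in $\beta$. At a nearby $\beta'$, it solves the TAP equation at $\beta$ up to $O(|\beta-\beta'|)+o(1)$. By (b), it cannot move continuously out of a ball of that order around $m_\beta$. This completes (a).

**Proof of (c).** Averaging over the fresh couplings gives $\mathbb Ee^{\beta H(\sigma)}=e^{N\Psi(\sigma)}$. This weight depends on finitely many linear statistics of $\sigma$. Partition the configurations into $e^{o(N)}$ cells on which these statistics are nearly constant. A cell with barycentre $n$ contains at most $e^{NS(n)}$ configurations. It therefore suffices to bound $\Psi(m+\delta)$.

For small $\delta$, we have $\Psi\le f-c\|\delta\|^2+o(1)$. For any $\delta$,
$$\Psi\le f-\tfrac12\|\delta\|^2+C\|\delta_\parallel\|\|\delta\|+o(1).$$
If $\eta$ is small, these two bounds cover all $\delta$ with $\|\delta_\parallel\|\le\eta$. Markov's inequality gives (c).

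**Proof of (d).** By (c), we may assume $R\le\rho$, with $\rho$ small. The averaged weight is then $e^{N(f+O(\rho))}$ times the product measure with mean $m$.

Tilting the fresh couplings by $e^{\beta H(\sigma)}$ shifts the local fields by $\beta[v\sigma-\xi''(q)(1-q)m]+O(\rho)$. Their fluctuations are independent with variance $v+O(\rho)$, apart from finitely many directions. The revealed part of the field is $\nabla H(x)+P\nabla^2H(x)(\sigma-x)$, where $x=P\sigma$. Under the product measure, its last term is small except with exponentially small probability.

Thus $h$ is close to $g(m)+\beta v\sigma+\sqrt vZ$. Independence of the sites gives a positive exponential cost to a deviation $\eta'$ from $\pi_\beta$. Choosing $\rho$ small compared with this cost proves (d). ∎

### The dynamics first fills the state

During the waiting period, $(J,\sigma(t))$ has the planted law. Run (10) at $\beta_1$ with $\sigma(t)$ in place of $\sigma^*$. The output is an approximate TAP solution, has overlap $q$ with $\sigma(t)$, and is Lipschitz in $\sigma(t)$.

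Applying Lemma 3(b) along a fine time grid shows that this output stays within $o(1)$ of $m_{\beta_1}$. Hence $\sigma(t)\cdot m_{\beta_1}\approx q$ over bounded times. By Lemma 2, the mean $x_t=\mathbb E[\sigma(t)|J,\sigma^*]$ then satisfies
$$x_t\cdot m_{\beta_1}\approx q,\qquad P\sigma(t)\approx Px_t.\tag{11}$$
These statements persist over a time interval that grows slowly enough. Within it, choose $t_0\le\tau$ at which the law $\nu$ of $\sigma=\sigma(t_0)$, given $(J,\sigma^*)$, is metastable.

To bound the entropy of $\nu$, observe $y=s\sigma+\sqrt sZ$. The posterior of $\sigma$ is metastable in the field $y$, by the chain rule for relative entropy. Apply the Proposition to it, with its mean $x^{(s)}$ as label. Let $m$ be the resulting vector, and let $q'=\|m\|^2$.

Under planting, $\sigma_i(\beta_1h_i+y_i)$ is empirically Gaussian, with mean and variance $s+p\beta_1^2$. Deconvolving (4), we find that $\sigma(\beta_1g+y)$ is Gaussian with mean and variance $\lambda=s+\beta_1^2\xi'(q')$. Hence $q'=F(\lambda)$.

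By Lemma 1, $q'\le F(\lambda_s)$, where $\lambda_s$ is the unique solution of $\lambda-\beta_1^2\xi'(F(\lambda))=s$ above $\lambda_1$. Since $\mathbb E\|x^{(s)}\|^2=\mathbb E\,x^{(s)}\cdot\sigma\approx\mathbb E\,x^{(s)}\cdot m$, we get
$$\mathbb E\|x^{(s)}\|^2\le F(\lambda_s)+o(1).$$

At $s=0$, this bound and (11) give $x_{t_0}\approx m_{\beta_1}$. So $R=o(1)$ at time $t_0$. Next we integrate over $s$, using the identity $\mathbb ES(\nu)/N=\frac12\int_0^\infty(1-\mathbb E\|x^{(s)}\|^2)\,ds$ from [24]. Fatou's lemma and the change of variable $s\mapsto\lambda_s$ give
$$\liminf\frac{\mathbb ES(\nu)}N\ge\frac12\int_0^\infty[1-F(\lambda_s)]\,ds=\mathbb ES(\tanh u)-\Omega(q)=f(\beta_1)-\beta_1^2.$$

As $\mathbb EH/N\to\beta_1$, the variable $N^{-1}[\log\nu(\sigma)-\beta_1H(\sigma)]+f(\beta_1)$ has mean at most $o(1)$. Its negative part tends to zero in probability, by Lemma 3(c) with $\rho=0$. That part is uniformly integrable, by the bound on $H$. So the variable itself tends to zero. After discarding an event of vanishing probability,
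$$\nu(\sigma)\le e^{\beta_1H(\sigma)-Nf(\beta_1)+o(N)}.\tag{12}$$

### Proof of Theorem 1

We first show that, for a metastable measure, a field distribution close to $\pi_\beta$ forces the exact energy.

Consider a law of the form (4), with $y=0$, label $u$ and self-overlap $q'$. Suppose its marginal on $(u,\sigma,h)$ is exactly $\pi_\beta$. Deconvolving conditionally on $(u,\sigma)$ gives
$$\beta g=u+\Delta\sigma+\sqrt\Delta Z,\qquad\Delta=\beta^2[\xi'(q')-\xi'(q)]\ge0.$$
Then $q'=Q(\Delta)$. Condition (S3) forces $\Delta=0$, so $m=\tanh u$.

By compactness, there is $\eta'>0$, uniform in $\beta$, such that a marginal within $\eta'$ of $\pi_\beta$ implies $\|m-\tanh u\|<\eta$. Lemma 3(b) then gives $m\approx m_\beta$. Consequently, for a sample from any metastable measure, w.h.p.
$$\text{empirical law within $\eta'$ of }\pi_\beta\quad\Longrightarrow\quad H/N\approx e(\beta).\tag{13}$$

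Now define the lag
$$\mathcal D(t)=f(\beta(t))-f(\beta_1)-\mathcal W(t)=\int[e(\beta)-H/N]\,d\beta.$$
Let $\mathcal A$ be the union of the shell $\eta/2\le R\le\eta$ and the set in Lemma 3(d). By (3), (12) and Lemma 3, there is $c>0$ such that at every $t\ge t_0$,
$$\mathbb P\big(\sigma(t)\in\mathcal A,\ \mathcal D(t)\le2c\big)\le e^{-2cN}.\tag{14}$$
Here we have removed the exceptional disorder and the event discarded in (12).

Stop the process when $\mathcal D$ reaches $c$ or $R$ reaches $3\eta/4$.

In the second case, with probability at least $1/e$, no spin is updated during the next time $1/N$. The process then spends that time in the shell. Integrating (14) over time bounds the probability of this case by $CN\tau e^{-2cN}$, which tends to zero.

Before stopping, (14) gives the hypothesis of (13) w.h.p. at each time. All but a vanishing fraction of times are metastable. Thus $\int|e-H/N|\,|d\beta|=o(1)$ up to the stopping time, which excludes the first case.

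So w.h.p. the process is never stopped, and $\mathcal D=o(1)$ throughout. We can now repeat (14) with arbitrarily small $\rho$ and $\eta'$ in Lemma 3(c,d). At every $\beta$, it gives $R\to0$ and convergence of the empirical law to $\pi_\beta$. The first gives the overlap, since $\sigma^*\in\mathcal V$. The second gives the energy. ∎

## 6. What about starting from high temperature?

An annealing from high temperature meets the glass at $T_d$, where the state is marginal and Theorem 1 does not apply. The same tools still give an explicit guarantee. Let $\varphi$ and $\mathcal N$ be the standard Gaussian density and distribution function.

**Theorem 2.** Let $p\ge3$ and $0<a\le\sqrt p\,\beta_d$. Define $\theta>0$ and $x_*$ by
$$\theta+4p(p-1)\theta^2\int_0^\infty s^2\varphi(s+a)\,ds=1,\qquad x_*=a+2p\theta\int_0^\infty\frac{s\,\varphi(s+a)}{\sqrt{1+e^{-2as}}}\,ds.$$
Anneal the unplanted model from a uniform configuration, with $\beta=t/\tau$ and $\tau\to\infty$ at any speed. For every $\varepsilon>0$ and every large enough fixed $\beta$, the energy at $\beta$ is w.h.p. at most $-x_*/\sqrt{2p}+\varepsilon$.

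*Proof.* Put $s_i=\sigma_ih_i/\sqrt p$ and $b=\sqrt p\,\beta$. The mean of the $s_i$ is $x=\sqrt p\,H/N$. For fixed $\sigma$, the $s_i$ are Gaussian, with covariance $\delta_{ij}+(p-1)/N$ to leading order.

Condition on their mean and apply Sanov's theorem. An empirical law $\rho$ with mean $x$ then has cost $x^2/2p+\mathrm{KL}(\rho\|\varphi_x)$, where $\varphi_x$ is the unit Gaussian centred at $x$. Averaging (3) over $J$ shows that w.h.p., for some $\rho$ within $o(1)$ of the empirical law,
$$p\mathcal W\le bx-x^2/2-p\,\mathrm{KL}(\rho\|\varphi_x)+o(1).\tag{15}$$

**Above $T_d$.** Restrict to $\beta\le\beta'<\beta_d$. If the lag $\beta^2/2-\mathcal W$ is small, (15) forces $\rho$ to be close to $\varphi_b$.

For $\rho=\varphi_b$ exactly, deconvolving (4) gives $q'=F(\beta^2\xi'(q'))$, hence $q'=0$. By compactness, a small lag therefore forces a small $q'$ at metastable times.

On the other hand, $m=\tanh\beta g$ implies $q'\le\beta\,m\cdot g\le Cq'^{p/2}$. Since $p\ge3$, a small $q'$ must vanish. Then (4) gives $H/N\approx\beta$. Stopping when the lag reaches a small constant, as in Section 5, shows that it remains $o(1)$. By continuity, $p\mathcal W\approx a^2/2$ at $b=a$.

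**Beyond $b=a$.** Put $d=x-a$ and $Y(b)=\int_a^bd\,db'$. At metastable times, (6) says that the sign of $s$, given $|s|$, has mean $\tanh(b|s|)$. Under $\varphi_a$ this mean is $\tanh(a|s|)$.

Let $k_b(s)$ be the relative entropy of the first of these two-point laws with respect to the second. Then $\partial_bk_b=(b-a)s^2\operatorname{sech}^2(bs)$. With expectations taken under $\varphi_a$,
$$\mathrm{KL}(\rho\|\varphi_a)\ge-\log\mathbb Ee^{-k_b}\ge I(b):=\mathbb E[1-e^{-k_b}].$$
Also $\mathrm{KL}(\rho\|\varphi_x)=\mathrm{KL}(\rho\|\varphi_a)-d^2/2\ge0$. So, up to $o(1)$, (15) gives
$$Y\le(b-a)d-\tfrac12d^2,\qquad Y+pI\le(b-a)d+\tfrac{p-1}2d^2.\tag{16}$$
The first inequality holds at every $b$, and the second at metastable times.

Take a subsequential limit of the Lipschitz functions $Y$. The first inequality shows that $Y/(b-a)$ is nondecreasing and tends to zero as $b\downarrow a$. Hence $Y\ge0$ and $d\ge-o(1)$. The second inequality then bounds $Y'$ from below by its nonnegative root in $d$. As a function of $Y$, that root is increasing, with slope at most $1/(b-a)$.

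We compare $Y$ with a multiple of
$$Y_0(b)=p(b-a)\int_a^b\frac{I(b')}{(b'-a)^2}\,db'.$$
This function satisfies $(b-a)Y_0'-Y_0=pI$ and $(b-a)Y_0''=pI'$. Set $M=4\int_0^\infty s^2\varphi(s+a)\,ds$, which bounds $\mathbb E[s^2\operatorname{sech}^2(as)]$. Then $0\le I'\le M(b-a)$. It follows that $Y_0'\le pM(b-a)$, and then that $Y_0'^2\le2p^2MI$.

By the choice of $\theta$, the function $Y_*=\theta Y_0$ is a subsolution:
$$(b-a)Y_*'+\tfrac{p-1}2Y_*'^2\le Y_*+pI.$$
So $(Y-Y_*)/(b-a)$ is nondecreasing wherever it is negative. It starts at zero, and therefore $Y\ge Y_*$. The first inequality of (16) now gives, at every $b$,
$$x\ge a+p\theta\int_a^b\frac{I(b')}{(b'-a)^2}\,db'-o(1).$$

Finally, $k_b\le\log(1+e^{-2a|s|})$, so
$$1-e^{-k_b}\ge k_be^{-k_b/2}\ge k_b\,(1+e^{-2a|s|})^{-1/2}.$$
Integration by parts gives $\int_a^\infty k_b\,(b-a)^{-2}db=|s|(1-\tanh a|s|)$. Averaging over $\varphi_a$ yields $x_*$. ∎

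**The 3-spin glass.** The published value $T_d=0.681598$ [11] allows $a=1.796$. Then $\varphi(a)=0.079520$ and $1-\mathcal N(a)=0.036247$. These give
$$\int_0^\infty s\,\varphi(s+a)\,ds>0.01441,\qquad\int_0^\infty s^2\varphi(s+a)\,ds<0.0104,$$
and so $\theta>0.828$.

Use $(1+e^{-2as})^{-1/2}\ge1-e^{-2as}/2$ and $\varphi(s+a)\le\varphi(a)e^{-as}$. The square root in $x_*$ then lowers the integral by at most $\varphi(a)/(18a^2)<0.00137$. Hence $x_*>1.8607$, and the annealing ends below $-0.7596$.

The zero-temperature one-step solution [9, eq. (2.7)] has energies
$$-\frac1{\sqrt6}\Big[t+\frac{3\varphi(t)}{\mathcal N(t)}\Big],\qquad t>0.$$
The threshold, where the complexity is maximal, is the highest of them. Taking $t=1.12$ shows that it is no lower than $-0.7577$. **Slow annealing of the Ising 3-spin glass therefore ends strictly below the threshold states.**

## 7. Conclusion and open questions

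The agreement seen in [1] for starts below $T_d$ is an identity in the stable range, for every $p\ge3$. The annealing curve is the same on long constant, polynomial and small exponential time scales. From infinite temperature, the 3-spin glass provably passes the one-step threshold.

Some of the observations of [1] remain unproved. Theorem 1 stops at the first instability of the followed state and excludes a start exactly at $T_d$. The bound of Theorem 2 is not expected to be sharp, and it does not show that annealing passes the marginal states of [11]. The Proposition needs no stability assumption, so it remains available for both questions.
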